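\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\perf}{\mathsf{perf}}
\newcommand{\op}{\mathsf{op}}
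\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\NChow}{NChow}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\NNum}{NNum}
\DeclareMathOperator{\NMAM}{NMAM}
\DeclareMathOperator{\MAT}{MAT}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\KMM}{KMM}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sGal}{sGal}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\begin{document}

\title{Adams descent for noncommutative motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The twisted sector of the symmetric square of a dg category defines an endofunctor $\Psi$ of noncommutative motives. We prove that $\Psi$ restores exactly what is lost in passing from commutative to noncommutative motives. Chow motives and Voevodsky's mixed motives embed fully faithfully into noncommutative motives $N$ equipped with an isomorphism $\Psi N\simeq N$. In characteristic zero this gives, without any standard conjecture, a noncommutative motivic Galois supergroup which surjects onto the entire classical one. We then prove a converse. A noncommutative mixed motive built from Kimura-finite motives comes from a Voevodsky motive if and only if it is abstractly isomorphic to its image under $\Psi$. Finally, we classify noncommutative mixed Artin motives over number fields, where all of them are commutative, and we exhibit one over $\bbC$ which is not a direct summand of any commutative motive.
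\end{abstract}

\maketitle

\section{Introduction}
This article is about recognizing the commutative motives among the noncommutative ones. The tool is a categorical Adams operation, which makes sense for every dg category.

\subsection*{Commutative and noncommutative motives}
Let $k$ be a base field and $F$ a field of coefficients of characteristic zero. Following an idea of Kontsevich, Tabuada \cite{Tab13,Tab14} constructed $\otimes$-functors
\[
\Phi:\Chow(k)_F\too\NChow(k)_F, \qquad \Phi:\DM_{gm}(k)_\bbQ\too\KMM(k)_\bbQ
\]
from Chow motives and from Voevodsky's mixed motives to their noncommutative counterparts.

Marcolli and Tabuada \cite{MT} measured how far these functors are from being embeddings. A category of Chow motives generated by varieties embeds fully only when the varieties have dimension zero. In the mixed setting, and in characteristic zero, fullness fails even in dimension zero. Assuming the standard conjectures and their noncommutative versions, the induced homomorphism of motivic Galois groups is not surjective: it has cokernel $\bbG_m$. The common cause is that $\Phi$ sends the Tate motive to the unit.

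\subsection*{Motivating questions}
One would like to repair these defects by a structure which belongs to the theory of dg categories and makes no reference to varieties.

\smallbreak
Question I: \textit{Is there a structure on noncommutative motives which recovers the Tate twist, and with it all Chow motives and all Voevodsky motives?}

Question II: \textit{Does it recover the whole motivic Galois group?}

Question III: \textit{Which noncommutative mixed motives come from Voevodsky motives?}

Question IV: \textit{Do all noncommutative mixed Artin motives come from Voevodsky motives?}

\subsection*{Statement of results}
We assume throughout that $\mathrm{char}(k)\neq 2$. Let $G=\{1,\sigma\}$ be the group of order two. The symmetric square of a dg category $\cA$ is the crossed product
\[
S(\cA):=(\cA\otimes_k\cA)\rtimes G,
\]
where $\sigma$ exchanges the factors. It has an involution $s$ which sends $\sigma$ to $-\sigma$. We write $\cU(\cA)$ for the noncommutative motive of $\cA$, and $\cU(X)$ for that of $\perf(X)$.

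\begin{theorem}\label{thm:functor}
There is an $F$-linear lax symmetric monoidal endofunctor $\Psi$ of $\NChow(k)_F$ such that $\Psi\,\cU(\cA)$ is the direct summand of $\cU(S(\cA))$ on which $s$ acts by $-1$. It has the following properties.
\begin{itemize}
\item[(i)] The unit $\one\to\Psi\one$ is invertible, and the maps $\mu:\Psi N\otimes\Psi N'\to\Psi(N\otimes N')$ are split monomorphisms.
\item[(ii)] If $\mathrm{char}(k)=0$ and $F=\bbQ$, then $HH_*(\Psi N)\simeq HH_*(N)$, naturally in $N$.
\end{itemize}
\end{theorem}

An \emph{Adams structure} on $N$ is an isomorphism $\alpha:\Psi N\to N$. Given two objects with Adams structures, $\Hom(N,N')$ carries the operator
\begin{equation}\label{eq:T}
T(f):=\alpha'\circ\Psi(f)\circ\alpha^{-1}.
\end{equation}
Let $\NChow(k)_F^\Psi$ be the category whose objects are the pairs $(N,\alpha)$ and whose morphisms are those fixed by $T$. We use the same notation for any category on which $\Psi$ acts. The next result answers Question I for pure motives.

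\begin{theorem}\label{thm:pure}
For every smooth projective $k$-scheme $X$, the motive $\cU(X)$ has a canonical Adams structure $\alpha_X$. These structures lift $\Phi$ to a fully faithful functor
\[
\widetilde\Phi:\Chow(k)_F\too\NChow(k)_F^\Psi ,
\]
which sends the Lefschetz motive to $(\one,2)$.
\end{theorem}

In particular, $X$ and $Y$ have isomorphic Chow motives if and only if the pairs $(\cU(X),\alpha_X)$ and $(\cU(Y),\alpha_Y)$ are isomorphic.

When $\mathrm{char}(k)=0$, we define in \S\ref{sec:galois} a numerical version $\NNum^\Psi(k)_\bbQ$ of the category of motives with Adams structure. It answers Question II.

\begin{theorem}\label{thm:galois}
Assume that $\mathrm{char}(k)=0$. The category $\NNum^\Psi(k)_\bbQ$ is abelian semi-simple, and it becomes neutral super-Tannakian over $\overline\bbQ$. The functor $\widetilde\Phi$ induces a fully faithful $\otimes$-functor $\Num(k)_\bbQ\to\NNum^\Psi(k)_\bbQ$, and hence a surjection
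\[
\sGal(\NNum^\Psi(k)_{\overline\bbQ})\twoheadrightarrow\sGal(\Num(k)_{\overline\bbQ}).
\]
\end{theorem}

No conjecture is assumed here. Both $\mathrm{Gal}(\overline k/k)$ and the group $\bbG_m$ missed in \cite{MT} are quotients of the group on the left.

\subsection*{Noncommutative mixed motives}
Now let $k$ be perfect. Let $\cG(k)\subset\KMM(k)_\bbQ$ be the thick subcategory generated by the motives of smooth projective $k$-schemes. It contains the image of $\Phi$. It is also a full subcategory of the category $\cM(k)$ of $\bbA^1$-invariant localizing motives with rational coefficients; see \S\ref{sub:mixed}.

\begin{theorem}\label{thm:mixed}
\begin{itemize}
\item[(i)] The same construction defines a colimit-preserving endofunctor $\Psi$ of $\cM(k)$, which restricts to a $\otimes$-autoequivalence of $\cG(k)$.
\item[(ii)] There is a $\otimes$-isomorphism $\alpha:\Psi\Phi\simeq\Phi$, and the resulting functor
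\[
\widetilde\Phi:\DM_{gm}(k)_\bbQ\too\cG(k)^\Psi
\]
is fully faithful.
\end{itemize}
\end{theorem}

Thus every Voevodsky motive is fixed by $\Psi$. Our main result is the converse. Let $\cG_{fd}(k)\subseteq\cG(k)$ be the thick subcategory generated by the images of the Kimura-finite Chow motives. It contains the motives of curves and of abelian varieties, and Kimura's conjecture \cite{Kimura} predicts that it is all of $\cG(k)$. An operator on a $\bbQ$-vector space is \emph{locally finite} if every vector lies in a finite-dimensional stable subspace.

\begin{theorem}\label{thm:descent}
\begin{itemize}
\item[(i)] An object $N$ of $\cG_{fd}(k)$ is isomorphic to $\Phi(M)$ for some $M\in\DM_{gm}(k)_\bbQ$ if and only if $\Psi N\simeq N$.
\item[(ii)] An arbitrary object $N$ of $\cG(k)$ has this form if and only if it admits an Adams structure for which $T$ is locally finite on $\Hom(\cU(X)[n],N)$, for all smooth projective $X$ and all $n\in\bbZ$.
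\end{itemize}
\end{theorem}

This answers Question III inside $\cG(k)$. In item (i) the isomorphism is subject to no condition at all.

We turn to Question IV. The category $\NMAM(k)_\bbQ$ of noncommutative mixed Artin motives \cite{MT} is the thick subcategory of $\cG(k)$ generated by the finite \'etale $k$-schemes. For a number field $k$, let $\MAT(k)$ be the abelian category of mixed Artin--Tate motives \cite{DG,Wil}.

\begin{theorem}\label{thm:artin}
\begin{itemize}
\item[(i)] If $k$ is a number field, every object of $\NMAM(k)_\bbQ$ is isomorphic to $\Phi(A\oplus B[-1])$ with $A,B\in\MAT(k)$. The motives $A$ and $B$ are unique up to isomorphism.
\item[(ii)] There is an object $N\in\NMAM(\bbC)_\bbQ$ with $\Psi N\not\simeq N$, which is not a direct summand of $\Phi(M)$ for any $M\in\DM_{gm}(\bbC)_\bbQ$.
\end{itemize}
\end{theorem}

\subsection*{Earlier work}
Adams operations were obtained from cyclic powers by Atiyah \cite{Atiyah}. Nori \cite{Nori} used localization to the diagonal of a power to prove the Riemann--Roch theorem, and the computation in \S\ref{sec:pure} is of the same kind. Proposition~\ref{prop:alpha} is a case of the orbifold decomposition of Tabuada and Van den Bergh \cite{TVdB}; we include a direct proof. Symmetric powers of categories are due to Ganter and Kapranov \cite{GK}. Theorem~\ref{thm:functor}(ii) is a case of the known computation of their Hochschild homology \cite{ABL,Nordstrom}.

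On the commutative side, rational motivic cohomology is an eigenspace of the Adams operations on the spectrum $KGL_\bbQ$; see \cite{Riou,CD}. The point here is that the operation acts on the \emph{objects} of the noncommutative theory, for all dg categories, and that its fixed objects descend. Theorem~\ref{thm:artin}(i) is modelled on Keller's theorem on orbit categories of hereditary categories \cite{Keller}.

\subsection*{Future research}
We do not settle the broadest form of Question III, which asks whether the motive of every saturated dg category lies in $\cG(k)$. Nor do we know whether $\Psi$ is an equivalence, or whether the maps $\mu$ are invertible, outside $\cG(k)$. A saturated dg category for which $\mu$ is not invertible in $\cM(k)$ would answer that broad question in the negative.

\medbreak
\noindent\textit{Conventions:} Tensor products of dg categories are over $k$. The pseudo-abelian envelope is written $(-)^\natural$. For a stable $\infty$-category, $\Hom$ and $(-)^\Psi$ refer to the homotopy category.

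\section{Differential graded categories}\label{sec:dg}
We consider dg categories up to derived Morita equivalence. A dg category is \emph{saturated} if it is smooth and proper.

Let $G$ act on a dg category $\cD$. The crossed product $\cD\rtimes G$ has the objects of $\cD$, and its complexes of morphisms are $\cD(x,y)\oplus\cD(\sigma x,y)\cdot\sigma$. Its modules are the equivariant $\cD$-modules. Since $2$ is invertible, every equivariant module is a direct summand of the module induced from its underlying $\cD$-module. Hence it is perfect exactly when the underlying module is perfect:
\[
\perf(\cD\rtimes G)\simeq\perf(\cD)^{hG}.
\]
The involution $s$ acts on this category as the tensor product with the sign character $\sgn$. For a smooth quasi-projective scheme $X$ we obtain
\[
S(\perf(X))\simeq\perf([X\times X/G]).
\]

\begin{lemma}\label{lem:saturated}
If $\cA$ is saturated, then so is $S(\cA)$.
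\end{lemma}
\begin{proof}
Properness is clear. Put $\cD=\cA\otimes\cA$ and $S=S(\cA)$. The $S$-bimodule $S\otimes_\cD S$ is induced from the diagonal bimodule of $\cD$, so it is perfect. Averaging over $G$ shows that it contains the diagonal bimodule of $S$ as a direct summand.
\end{proof}

\begin{lemma}\label{lem:exact}
Let $\cA\to\cB\to\cC$ be a short exact sequence of dg categories. There are $\perf(BG)$-linear short exact sequences
\[
S(\cA)\too\cI\too\cA\otimes\cC,\qquad \cI\too S(\cB)\too S(\cC),
\]
and $\sgn$ acts on $\cA\otimes\cC$ by a functor isomorphic to the identity.
\end{lemma}
\begin{proof}
Let $\cJ\subset\perf(\cB\otimes\cB)$ be the thick subcategory generated by $\cA\otimes\cB$ and $\cB\otimes\cA$. It is the kernel of the localization $\cB\otimes\cB\to\cC\otimes\cC$.

Let $L$ be the localization functor on $\cB$-modules which kills $\cA$. For $a\in\cA$ and $b\in\cB$, the localization of $a\boxtimes b$ away from $\cA\otimes\cA$ is $a\boxtimes Lb$. The complex of maps from $a'\boxtimes b'$ to this module is $\cA(a',a)\otimes\cC(b',b)$, and the complex of maps from $b'\boxtimes a'$ is zero. Therefore
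\[
\cJ/(\cA\otimes\cA)\simeq(\cA\otimes\cC)\times(\cC\otimes\cA),
\]
and $\sigma$ exchanges the two factors.

Crossed products preserve short exact sequences, so we may take $\cI=\cJ\rtimes G$. An equivariant object of the last product is determined by its first component, which is unchanged by the twist by $\sgn$.
\end{proof}

\section{Noncommutative motives}\label{sec:motives}
We collect the known results that we use.

\subsection{Pure motives}\label{sub:pure}
The category $\NChow(k)_F$ is the pseudo-abelian envelope of the category of saturated dg categories with morphisms $K_0(\cA^\op\otimes\cB)_F$. It is a rigid symmetric monoidal category. For smooth projective schemes, a class $f\in K_0(X\times Y)_F$ is regarded as the morphism $\cU(X)\to\cU(Y)$ with kernel $f$. By the Grothendieck--Riemann--Roch theorem, the bijections
\begin{equation}\label{eq:GRR}
c:K_0(X\times Y)_F\too\bigoplus_i CH^{\dim X+i}(X\times Y)_F,\qquad c(f)=\ch(f)\cdot p_X^*\td(X),
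\end{equation}
respect identities, composition and tensor products. (We take $X$ equidimensional; the general case follows by additivity.)

A Chow motive is a triple $(X,p,r)$. A morphism $(X,p,r)\to(Y,q,r')$ is a cycle of codimension $\dim X+r'-r$ compatible with the projectors. The functor $\Phi$ sends $(X,p,r)$ to $(\cU(X),c^{-1}(p))$ and acts by $c^{-1}$ on morphisms; see \cite{Tab13}.

\subsection{Mixed motives}\label{sub:mixed}
Let $k$ be perfect. Let $\cU$ now denote the universal functor from dg categories to a $\bbQ$-linear presentable stable $\infty$-category $\cM(k)$ with the following three properties. It preserves filtered colimits, it sends short exact sequences to exact triangles, and it inverts the functors $\cA\to\cA[t]$.

The functor $\cU$ is symmetric monoidal. A lax symmetric monoidal functor with the same three properties extends to a colimit-preserving lax symmetric monoidal functor on $\cM(k)$. Moreover,
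\[
\Hom(\one[n],\cU(\cA))=KH_n(\cA)_\bbQ .
\]
For these facts see \cite{BGT,BGT2,HSS,Tab15,Efimov}.

Since $K=KH$ on smooth schemes, the smooth projective schemes generate equivalent thick subcategories of $\KMM(k)_\bbQ$ and of $\cM(k)$. We regard $\cG(k)$ as a subcategory of $\cM(k)$. Since $\cU$ is an additive invariant, it also induces a $\otimes$-functor from $\NChow(k)_\bbQ$ to the homotopy category of $\cM(k)$.

We need the construction of $\Phi$ at the level of $\infty$-categories. It rests on two theorems.
\begin{itemize}
\item[(a)] Restriction to smooth schemes is fully faithful on colimit-preserving symmetric monoidal functors from $\SH(k)$ to a presentably symmetric monoidal stable $\infty$-category. Its image consists of the symmetric monoidal functors which satisfy Nisnevich descent and $\bbA^1$-invariance and which invert $(\bbP^1,\infty)$; see \cite{Robalo}.
\item[(b)] The category $\DM(k)_\bbQ$ is the direct factor of $\SH(k)_\bbQ$ on which the symmetry of $\bbP^1\wedge\bbP^1$ is the identity. Its subcategory $\DM_{gm}(k)_\bbQ$ of compact objects is rigid, and is generated as a thick subcategory by Tate twists of motives of smooth projective schemes; see \cite[\S15--16]{CD}.
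\end{itemize}
Apply these to $X\mapsto\cU(X)$, viewed as a functor to the ind-completion of the opposite of the thick subcategory that it generates, and then dualize. One obtains an exact $\otimes$-functor
\[
\Phi:\DM_{gm}(k)_\bbQ\too\cG(k),\qquad \Phi(M_{gm}(X)^\vee)=\cU(X)\quad\text{for $X$ smooth}.
\]
In particular, $\cU(X)$ lies in $\cG(k)$ for every smooth $X$.

The class $1-[\cO(-1)]\in K_0(\bbP^1)$ gives an isomorphism $b:\Phi(\bbQ(1)[2])\to\one$. The comparison theorem of \cite{Tab14} says that the map
\begin{equation}\label{eq:orbit}
\bigoplus_{i\in\bbZ}\Hom(M,M'(i)[2i])\too\Hom(\Phi M,\Phi M'),\qquad f\mapsto(\id\otimes b^{\otimes i})\circ\Phi(f),
\end{equation}
is bijective. This amounts to the decomposition $KGL_\bbQ\simeq\bigoplus_i\bbQ(i)[2i]$ given by the powers of the Bott class; see \cite{Riou} and \cite[\S14]{CD}.

\section{Proof of Theorem~\ref{thm:functor}}\label{sec:functor}
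Put $e=(1-s)/2$. By Lemma~\ref{lem:saturated} we may define $\Psi\,\cU(\cA):=(\cU(S(\cA)),e)$ for $\cA$ saturated.

A perfect equivariant $(\cA\otimes\cA)$-$(\cB\otimes\cB)$-bimodule $Q$ defines a functor on equivariant modules, and hence a morphism
\[
\langle Q\rangle:\cU(S(\cA))\too\cU(S(\cB)).
\]
This morphism is additive in $Q$, and $s\circ\langle Q\rangle=\langle Q\otimes\sgn\rangle=\langle Q\rangle\circ s$. If $Q$ is induced from the trivial subgroup, then $Q\otimes\sgn\simeq Q$, and so $e\circ\langle Q\rangle=0$.

For a perfect $\cA$-$\cB$-bimodule $P$, set $\Psi(P):=e\circ\langle P\boxtimes P\rangle$. Represent an exact triangle by a short exact sequence $0\to P'\to P\to P''\to0$. Then $P\boxtimes P$ has an equivariant filtration with quotients
\[
P'\boxtimes P',\qquad (P'\boxtimes P'')\oplus(P''\boxtimes P'),\qquad P''\boxtimes P''.
\]
The middle quotient is induced, so $\Psi(P)=\Psi(P')+\Psi(P'')$. Hence $\Psi$ is a homomorphism on Grothendieck groups. It respects identities and composition. We extend it $F$-linearly and then to the pseudo-abelian envelope.

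We now prove item (i). The unit $\one\to\Psi\one$ is the class $(1-[\sgn])/2$. It is invertible because $k[G]=k\times k$. Restriction from $G\times G$ to its diagonal subgroup gives a morphism
\[
\mathrm{res}:\cU(S(\cA))\otimes\cU(S(\cB))\too\cU(S(\cA\otimes\cB)).
\]
It intertwines both $s\otimes1$ and $1\otimes s$ with $s$, and it commutes with the functors defined by equivariant bimodules. It is also associative, symmetric and unital. It therefore induces a lax symmetric monoidal structure $\mu$. Restriction followed by induction equals $1+s\otimes s$, which is multiplication by $2$ on the image of $e\otimes e$. So $\mu$ is a split monomorphism.

For item (ii), decompose the Hochschild complex of $S(\cA)$ according to the product of the elements of $G$ which occur in a chain. The involution $s$ acts by $+1$ on the summand indexed by $1$, and by $-1$ on the summand indexed by $\sigma$. The second summand is naturally quasi-isomorphic to the $G$-coinvariants of the $\sigma$-twisted Hochschild complex of $\cA\otimes\cA$; see \cite{Bar}.

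This twisted complex is the twofold edgewise subdivision of the cyclic bar construction of $\cA$. Its homology is therefore $HH_*(\cA)$, and $G$ acts through the subgroup of order two of the circle \cite[\S1]{BHM}. As the circle is connected, the action on homology is trivial. The resulting isomorphism $HH_*(\Psi\,\cU(\cA))\simeq HH_*(\cA)$ is natural for dg functors. Every perfect $\cA$-$\cB$-bimodule comes from a dg functor $\cA\to\perf(\cB)$, so the isomorphism is natural on $\NChow(k)_\bbQ$. \qed

\section{Proof of Theorem~\ref{thm:pure}}\label{sec:pure}
Let $X$ be smooth projective of dimension $d$. Put $\cY=[X\times X/G]$, and let $\Delta:X\times BG\to\cY$ be the diagonal. A perfect complex $E$ on $X\times BG$ is the direct sum of its eigenspaces $E^+$ and $E^-$ for $\sigma$. The morphism
\[
[(\Delta^*-)^+]-[(\Delta^*-)^-]:\cU(\cY)\too\cU(X)
\]
changes sign under $s$. It therefore defines a morphism $\alpha_X:\Psi\,\cU(X)\to\cU(X)$. Since the trace of $\sigma$ is multiplicative, we have
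\begin{equation}\label{eq:mult}
\alpha_{X\times Y}\circ\mu=\alpha_X\otimes\alpha_Y .
\end{equation}
In the other direction, let $\beta_X:\cU(X)\to\Psi\,\cU(X)$ be $e\circ\Delta_*$, where complexes on $X$ are given the trivial action. Finally, put $\theta_X=\sum_i[\Omega^i_X]$. This class has rank $2^d$, so it is a unit of $K_0(X)_\bbQ$.

\begin{proposition}\label{prop:alpha}
The composite $\alpha_X\beta_X$ is multiplication by $\theta_X$, and both $\alpha_X$ and $\beta_X$ are isomorphisms.
\end{proposition}
\begin{proof}
The involution $\sigma$ acts by $-1$ on the conormal bundle of the diagonal. The kernel of $\Delta^*\Delta_*$ therefore has the cohomology sheaf $\Omega^i_X\otimes\sgn^{\otimes i}$, placed on the diagonal, in degree $-i$. The two signs $(-1)^i$ cancel, which proves the first assertion. It now suffices to show that $\beta_X$ has a right inverse.

Let $W=(X\times X\smallsetminus X)/G$, a smooth quasi-projective scheme. Since all the stacks involved are smooth, localization and d\'evissage give an exact sequence
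\[
K_0(\cY\times X\times BG)_F\xrightarrow{\ (\id\times\Delta)_*\ }K_0(\cY\times\cY)_F\too K_0(\cY\times W)_F .
\]
The middle term is $\End(\cU(\cY))$. On $W$ the character $\sgn$ is a line bundle $L$. The element $(1-[L])/2$ of $K_0(W)_\bbQ$ is idempotent, and it is nilpotent because it has rank zero. Hence it vanishes, and $e$ maps to zero in the last term.

It follows that $e=\Delta_*\circ(g^+,g^-)$ for some morphisms $g^\pm:\cU(\cY)\to\cU(X)$. Composing with $e$ gives $e=\beta_X\circ(g^+-g^-)$.
\end{proof}

\begin{proposition}\label{prop:eigen}
Under \eqref{eq:GRR}, the operator $T$ on $\Hom(\cU(X),\cU(Y))$ acts on $CH^{d+i}(X\times Y)_F$ as multiplication by $2^i$.
\end{proposition}
\begin{proof}
Let $P$ be a vector bundle on $X\times Y$. Apply in turn $\Delta_*$, the functor with kernel $P\boxtimes P$, and $\Delta^*$. By base change and the projection formula, the composite has kernel $P\otimes P$, with $\sigma$ exchanging the factors. Thus
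\[
\alpha_Y\circ\Psi(P)\circ\beta_X=[\mathrm{Sym}^2P]-[\Lambda^2P]=\psi^2[P],
\]
where $\psi^2$ is the second Adams operation. Both sides are additive in $P$. By Proposition~\ref{prop:alpha} we conclude that, for every $f$,
\begin{equation}\label{eq:formula}
T(f)=\psi^2(f)\cdot p_X^*\theta_X^{-1}.
\end{equation}

Let $\psi$ be the automorphism of the Chow ring which multiplies $CH^j$ by $2^j$. Then $\ch\circ\,\psi^2=\psi\circ\ch$. If $x_1,\dots,x_d$ are the Chern roots of the tangent bundle of $X$, then
\[
\psi(\td X)=\prod_j\frac{2x_j}{1-e^{-2x_j}}=2^d\,\td(X)\prod_j\frac1{1+e^{-x_j}}=2^d\,\td(X)\ch(\theta_X)^{-1}.
\]
Hence $c(Tf)=2^{-d}\,\psi(c(f))$.
\end{proof}

Let $(X,p,r)$ be a Chow motive. The projector $c^{-1}(p)$ is fixed by $T$, so $\alpha_X$ restricts to an Adams structure on its image. Set
\[
\widetilde\Phi(X,p,r):=(\Phi(X,p,r),\,2^{-r}\alpha_X).
\]
A morphism $f:\Phi(X,p,r)\to\Phi(Y,q,r')$ respects these structures exactly when
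\[
\alpha_Y\circ\Psi(f)\circ\alpha_X^{-1}=2^{r'-r}f .
\]
By Proposition~\ref{prop:eigen}, this holds exactly when $c(f)$ has codimension $d+r'-r$, that is, when $c(f)$ is a morphism of Chow motives. So $\widetilde\Phi$ is a fully faithful functor. The Lefschetz motive is $(\mathrm{Spec}\,k,\id,-1)$, and its image is $(\one,2)$. \qed

\section{Proof of Theorem~\ref{thm:galois}}\label{sec:galois}
Hochschild homology is a $\bbQ$-linear $\otimes$-functor from $\NChow(k)_\bbQ$ to finite-dimensional graded $k$-vector spaces. Put
\[
\cH:=(\NChow(k)_\bbQ/\mathrm{Ker}\,HH_*)^\natural .
\]
By Theorem~\ref{thm:functor}(ii), the functor $\Psi$ descends to $\cH$. The source and the target of the split monomorphism $\mu$ have Hochschild homology of the same dimension. Its complementary summand therefore vanishes in $\cH$, and $\Psi$ is a $\otimes$-endofunctor of $\cH$.

Consequently $\cH^\Psi$ is a pseudo-abelian rigid symmetric monoidal category. It satisfies $\End(\one)=\bbQ$, and $HH_*$ is a faithful $\otimes$-functor on it. Let $\cN$ be the ideal of morphisms $f$ such that $\mathrm{tr}(gf)=0$ for every morphism $g$ of $\cH^\Psi$ in the opposite direction. We define
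\[
\NNum^\Psi(k)_\bbQ:=(\cH^\Psi/\cN)^\natural .
\]

Semi-simplicity follows from the argument of Jannsen and Andr\'e--Kahn \cite{Jannsen,AK}, which we recall. The trace pairing takes values in $\bbQ$ and factors through finite-dimensional $k$-vector spaces. Hence it has finite rank, and the spaces of morphisms modulo $\cN$ are finite-dimensional.

Suppose that $f$ is nilpotent modulo $\cN$. Then the supertrace of $HH_*(f)^m$ vanishes for all large $m$. Each nonzero eigenvalue thus has the same multiplicity in even and in odd degrees, and so $\mathrm{tr}(f)=0$. If $f$ lies in the Jacobson radical of an endomorphism algebra modulo $\cN$, this applies to every $gf$, and hence $f\in\cN$. All endomorphism algebras modulo $\cN$ are therefore semi-simple. By \cite[Lemma~2]{Jannsen}, the category $\NNum^\Psi(k)_\bbQ$ is abelian semi-simple.

Every object of $\cH^\Psi$ is killed by a Schur functor, because this is true of its Hochschild homology and $HH_*$ is faithful. This property, as well as semi-simplicity, passes to the scalar extension $\NNum^\Psi(k)_{\overline\bbQ}$. By Deligne's theorem \cite{Deligne}, that category has a fiber functor to super $\overline\bbQ$-vector spaces.

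By \eqref{eq:mult}, $\widetilde\Phi$ induces a $\otimes$-functor $\Chow(k)_\bbQ\to\cH^\Psi$. It is full. Indeed, $T$ is diagonalizable by Proposition~\ref{prop:eigen}, so its fixed vectors surject onto the fixed vectors of any equivariant quotient. A full $\otimes$-functor preserves traces, and hence it preserves and reflects numerically trivial morphisms. We obtain a fully faithful $\otimes$-functor $\Num(k)_\bbQ\to\NNum^\Psi(k)_\bbQ$.

Extend scalars to $\overline\bbQ$ and restrict the fiber functor to $\Num(k)_{\overline\bbQ}$. By semi-simplicity, the image of $\Num(k)_{\overline\bbQ}$ is closed under subobjects. The induced homomorphism of supergroups is therefore surjective. \qed

\section{Proof of Theorem~\ref{thm:mixed}}\label{sec:mixed}
\subsection*{Construction of $\Psi$}
The functor $\cA\mapsto\cA\otimes\cA$, with values in dg categories with $G$-action, is symmetric monoidal, and $(-)^{hG}$ is lax symmetric monoidal. Hence $\cA\mapsto\cU(S(\cA))$ is a lax symmetric monoidal functor with values in modules over the commutative algebra $\cU(BG)$. Inverting the idempotent $e=(1-[\sgn])/2$ gives a lax symmetric monoidal functor
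\begin{equation}\label{eq:psi0}
\cA\mapsto\cU(S(\cA))[e^{-1}].
\end{equation}

This functor preserves filtered colimits. It sends short exact sequences to exact triangles by Lemma~\ref{lem:exact}, since $e$ acts by zero on $\cU(\cA\otimes\cC)$. Finally, $S(\cA[t])$ is non-negatively graded, with $S(\cA)$ in degree zero. Sending a morphism $a$ of degree $n$ to $au^n$ defines a dg functor $S(\cA[t])\to S(\cA[t])[u]$. This is a homotopy between the identity and the projection to degree zero, so \eqref{eq:psi0} inverts $\cA\to\cA[t]$.

Thus \eqref{eq:psi0} extends to a colimit-preserving lax symmetric monoidal endofunctor $\Psi$ of $\cM(k)$. By construction it is compatible with the functor of Theorem~\ref{thm:functor}.

By Proposition~\ref{prop:alpha}, $\Psi$ preserves $\cG(k)$. By \eqref{eq:mult}, $\mu$ is invertible on the generators of $\cG(k)$, and hence on all of $\cG(k)$. So $\Psi$ restricts to an exact $\otimes$-endofunctor of $\cG(k)$.

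\subsection*{Construction of $\alpha$}
For a smooth scheme $X$, the tensor product $\perf(X)\otimes\perf(X)\to\perf(X)$ is a $G$-equivariant map of commutative algebras, natural in $X$. On invariants it gives a map of commutative $\perf(BG)$-algebras
\[
S(\perf(X))\too\perf(X)\otimes\perf(BG).
\]
Since $\cU(BG)[e^{-1}]=\one$, we obtain a natural map of commutative algebras $\Psi\,\cU(X)\to\cU(X)$. For projective $X$ it is $\alpha_X$.

Such a map is the same as a symmetric monoidal transformation between the two symmetric monoidal functors $X\mapsto\Psi\,\cU(X)$ and $X\mapsto\cU(X)$. By facts (a) and (b) of \S\ref{sub:mixed}, it extends to a symmetric monoidal transformation $\alpha:\Psi\Phi\to\Phi$. This transformation is invertible because $\DM_{gm}(k)_\bbQ$ is rigid.

\subsection*{Full faithfulness}
We equip each $\Phi M$ with the Adams structure $\alpha_M$. The operators $T$ respect composition and tensor products, and the naturality of $\alpha$ means that $T$ fixes every $\Phi(f)$. By \eqref{eq:formula}, $T$ multiplies the class $1-[\cO(-1)]\in\Hom(\one,\cU(\bbP^1))$ by $2$. In other words, $T(b)=2b$. It follows that
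\begin{equation}\label{eq:weights}
T\ \text{acts on the $i$-th summand of \eqref{eq:orbit} as multiplication by } 2^i.
\end{equation}
The fixed vectors form the summand $\Hom(M,M')$, which proves item (ii).

By \eqref{eq:weights}, $T$ is bijective. Hence $\Psi$ is fully faithful on the objects $\Phi M$, and therefore on the thick subcategory $\cG(k)$ which they generate. Its essential image is thick and contains these objects. This completes the proof of item (i). \qed

\section{Proof of Theorem~\ref{thm:descent}}\label{sec:descent}
The conditions in both items are necessary by Theorem~\ref{thm:mixed} and \eqref{eq:weights}. We first prove that the condition in item (ii) is sufficient. We then show that local finiteness is automatic on $\cG_{fd}(k)$.

Extend $\Phi$ to a colimit-preserving functor $\DM(k)_\bbQ\to\Ind\cG(k)$, and extend $\Psi$ and $\alpha$ in the same way. Let $R$ be the right adjoint of $\Phi$. Passing to filtered colimits, \eqref{eq:orbit} remains bijective when $M$ is compact and $M'$ is arbitrary. Equivalently,
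\begin{equation}\label{eq:RPhi}
R\Phi(M')\simeq\bigoplus_{i\in\bbZ}M'(i)[2i].
\end{equation}

\subsection*{Descent}
Let $N\in\cG(k)$ have an Adams structure as in item (ii). For $C\in\DM(k)_\bbQ$ put
\[
V(C):=\Hom(\Phi C,N)=\Hom(C,RN).
\]
The operator $T$ is an automorphism of $V(C)$, natural in $C$. By the Yoneda lemma it is induced by an automorphism $\gamma$ of $RN$.

The isomorphism $b$ gives isomorphisms $c_i:\Phi C\to\Phi(C(-i)[-2i])$ with $T(c_i)=2^ic_i$. Composition with $c_i$ is a bijection
\begin{equation}\label{eq:twist}
V(C(-i)[-2i])\too V(C),\qquad\text{and}\qquad T(v\circ c_i)=2^i\,T(v)\circ c_i .
\end{equation}
Consider the compact objects $C$ for which $T$ is locally finite on $V(C[n])$ for all $n$. They form a thick subcategory, which is stable under Tate twists by \eqref{eq:twist}. By hypothesis it contains $M_{gm}(X)^\vee$ for every smooth projective $X$. Hence it is all of $\DM_{gm}(k)_\bbQ$.

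For compact $C$, the torsion $\bbQ[T^{\pm1}]$-module $V(C)$ is thus the direct sum of its primary components. These are indexed by the closed points of $\bbG_{m,\bbQ}$. For a set $\Sigma$ of closed points, let $V_\Sigma(C)$ be the sum of the corresponding components.

Multiplication by $2$ generates a free action of $\bbZ$ on the closed points, because it multiplies the norm of a point of degree $m$ by $2^m$. Let $\Sigma$ be a set of representatives of the orbits. Choose a sequence $q_1,q_2,\dots$ of minimal polynomials of points of $\Sigma$ in which each of them occurs infinitely often. Define
\[
M:=\mathrm{fib}\Bigl(RN\too\mathrm{colim}\bigl(RN\xrightarrow{q_1(\gamma)}RN\xrightarrow{q_2(\gamma)}\cdots\bigr)\Bigr).
\]
For compact $C$, the group of maps from $C$ to the colimit is $V(C)/V_\Sigma(C)$. Since $V(C[n])$ surjects onto this quotient for every $n$, the long exact sequence gives
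\[
\Hom(C,M)=V_\Sigma(C).
\]

Let $\varepsilon:\Phi M\to N$ be adjoint to the map $M\to RN$. By \eqref{eq:orbit}, the map that $\varepsilon$ induces on $\Hom(\Phi C,-)$ is the sum of the maps \eqref{eq:twist}:
\[
\Hom(\Phi C,\Phi M)=\bigoplus_{i\in\bbZ}V_\Sigma(C(-i)[-2i])\too V(C).
\]
The $i$-th summand goes isomorphically onto $V_{2^i\Sigma}(C)$. The sets $2^i\Sigma$ partition the closed points, so the map is bijective. As the objects $\Phi C$ generate $\Ind\cG(k)$, the morphism $\varepsilon$ is an isomorphism.

It remains to see that $M$ is compact. By \eqref{eq:RPhi}, the functor $\Hom(M,-)$ is a direct summand of
\[
\Hom(M,R\Phi(-))=\Hom(N,\Phi(-)),
\]
and the latter commutes with direct sums. Hence $M\in\DM_{gm}(k)_\bbQ$, which proves item (ii).

\subsection*{Local finiteness}
Item (i) follows from item (ii) and the next result. For the sake of the induction we allow non-invertible morphisms.

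\begin{proposition}
Let $N\in\cG_{fd}(k)$, let $a:\Psi N\to N$ be any morphism, and let $C\in\DM_{gm}(k)_\bbQ$. Then the operator $T_a(v)=a\circ\Psi(v)\circ\alpha_C^{-1}$ on $\Hom(\Phi C,N)$ is locally finite.
\end{proposition}
\begin{proof}
Suppose first that $N=\Phi(P)[m]$, where $P$ is a Kimura-finite Chow motive. The object $\Phi(P)$ is Kimura-finite. By \cite[\S9]{AK}, the algebra $E=\End(\Phi P)=\End(N)$ therefore has a nilpotent ideal of finite codimension. It follows that every finitely generated subalgebra of $E$ is finite-dimensional. Indeed, an ideal of finite codimension in a finitely generated algebra is finitely generated, so each of its powers has finite codimension.

Write $a=g\circ\alpha_{P[m]}$ with $g\in E$, so that $T_a(v)=g\circ T(v)$. By \eqref{eq:weights}, $g$ is a finite sum of eigenvectors of $T$. They generate a finite-dimensional subalgebra $E_0$ of $E$ which is stable under $T$. If $v$ is an eigenvector of $T$, then the finite-dimensional space $E_0\circ v$ is stable under $T$ and under $g$, and hence under $T_a$. Such eigenvectors span $\Hom(\Phi C,N)$, so $T_a$ is locally finite.

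Next let $N$ be a retract of $\Phi(P)[m]$, with inclusion $\iota$ and projection $\rho$. Put $a'=\iota\circ a\circ\Psi(\rho)$. Composition with $\iota$ is injective and intertwines $T_a$ with $T_{a'}$. So this case follows from the first one.

For the general case, recall that the negative $K$-groups of smooth schemes vanish. Hence $\Hom(\Phi P,\Phi P'[n])=0$ for $n>0$ and all Chow motives $P$ and $P'$. By Bondarko's theorem \cite[Thm.~4.3.2 and Prop.~5.2.2]{Bondarko}, the category $\cG_{fd}(k)$ has a bounded weight structure whose heart consists of the retracts of the objects $\Phi(P)$ with $P$ Kimura-finite. We give $\Phi(P)[m]$ the weight $m$. The functor $\Psi$ preserves the heart, so it is weight-exact.

Suppose that $N$ has weights in $[m,n]$. We argue by induction on $n-m$, the case $n=m$ having been treated. Choose an exact triangle
\[
N'\too N\too N''\too N'[1]
\]
with $N'$ of weight $m$ and $N''$ of weights in $[m+1,n]$. Since $\Hom(\Psi N',N'')=0$, the morphism $a$ extends to a morphism of triangles $(a',a,a'')$. The exact sequence
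\[
\Hom(\Phi C,N')\too\Hom(\Phi C,N)\too\Hom(\Phi C,N'')
\]
is then compatible with $T_{a'}$, $T_a$ and $T_{a''}$. The two outer operators are locally finite by induction, and hence so is the middle one.
\end{proof}

\section{Proof of Theorem~\ref{thm:artin}}\label{sec:artin}
We begin with item (i). Let $\cD\subset\DM_{gm}(k)_\bbQ$ be the thick subcategory generated by the Tate twists of Artin motives. Since $k$ is a number field, $\cD$ has a bounded $t$-structure for which Tate twists are exact. Its heart $\MAT(k)$ is of finite length, and $\Hom(A,A'[n])=0$ for $n\geq2$ and $A,A'\in\MAT(k)$; see \cite{DG,Wil}.

Extend the $t$-structure to $\Ind\cD$. For $A\in\MAT(k)$ and $L\in\Ind\cD$ there is an exact sequence
\begin{equation}\label{eq:uct}
0\to\Hom(A,H^{-1}(L)[1])\to\Hom(A,L)\to\Hom(A,H^0(L))\to0 .
\end{equation}
This holds for $L\in\cD$ by the vanishing just stated, and it passes to filtered colimits. In particular, an object of $\Ind\cD$ with no cohomology is zero.

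Let $R$ now be the right adjoint of $\Phi:\Ind\cD\to\Ind\NMAM(k)_\bbQ$. It is conservative and satisfies \eqref{eq:RPhi}. The isomorphism $b$ gives $RN\simeq RN(1)[2]$, naturally in $N$. Hence a morphism $f$ is invertible as soon as $H^0(Rf)$ and $H^1(Rf)$ are invertible.

Let $N\in\NMAM(k)_\bbQ$. The objects $H^j(RN)$ have finite length. Indeed, this holds for the generators by \eqref{eq:RPhi}, and it is preserved by shifts, cones and retracts. So $A:=H^0(RN)$ and $B:=H^1(RN)$ lie in $\MAT(k)$.

Put $M=A\oplus B[-1]$. By \eqref{eq:uct} there is a morphism $M\to RN$ which induces the identity on $H^0$ and $H^1$. By \eqref{eq:RPhi}, the unit $M\to R\Phi M$ also induces isomorphisms on $H^0$ and $H^1$. The adjoint morphism $\Phi M\to N$ is therefore invertible. Uniqueness follows from \eqref{eq:RPhi}, which recovers $A$ and $B$ as $H^0$ and $H^1$ of $R\Phi(A\oplus B[-1])$.

We now prove item (ii). The group $\Hom(\one[3],\one)=K_3(\bbC)_\bbQ$ contains a nonzero element $x$ of weight $2$, which comes from an imaginary quadratic field. It also contains a nonzero element $y$ of weight $3$, namely the symbol of three algebraically independent numbers. By \eqref{eq:weights}, $T(x)=4x$ and $T(y)=8y$. Define $N$ by the exact triangle
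\[
\one[3]\xrightarrow{\ x+y\ }\one\xrightarrow{\ u\ }N\too\one[4].
\]
Then $\Hom(\one,N)=\bbQ u$, and
\begin{equation}\label{eq:line}
\{z\in K_3(\bbC)_\bbQ\mid u\circ z=0\}=\bbQ\,(x+y).
\end{equation}
This line depends only on the isomorphism class of $N$. The object $\Psi N$ is the cone of $4x+8y$, so its line is $\bbQ\,(x+2y)$. Hence $\Psi N\not\simeq N$.

Suppose finally that $\iota:N\to\Phi M$ and $\rho:\Phi M\to N$ satisfy $\rho\iota=\id$. By \eqref{eq:weights}, we can write $\iota u$ as a finite sum $\sum_iv_i$ with $T(v_i)=2^iv_i$. Separating the eigenvalues in the equation $\iota u\circ(x+y)=0$ gives
\[
v_i\circ x+v_{i-1}\circ y=0\qquad\text{for all } i\in\bbZ .
\]
Write $\rho v_i=\lambda_iu$ with $\lambda_i\in\bbQ$. Then $u\circ(\lambda_ix+\lambda_{i-1}y)=0$, and \eqref{eq:line} forces $\lambda_i=\lambda_{i-1}$ for all $i$. Only finitely many $\lambda_i$ are nonzero, so they all vanish. This contradicts the equality $\sum_i\lambda_iu=\rho\iota u=u$. \qed

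\end{document}
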